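# Timelike sectional curvature bounds imply timelike Ricci curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lorentzian analogue of Petrunin's theorem, answering a question of Cavalletti and Mondino. A finite-dimensional, regular, globally hyperbolic Lorentzian length space with timelike curvature bounded below has integer dimension and carries a canonical volume measure. This measure satisfies the timelike curvature-dimension condition with the sharp constants. Finite dimensionality is also necessary.

## 1. Introduction

Kunzinger and Sämann [KS] defined timelike sectional curvature bounds by triangle comparison. Cavalletti and Mondino [CM1] defined timelike Ricci bounds by optimal transport. In [CM2] they posed the problem of whether the first kind of bound implies the second. Part of the problem is to find a reference measure. For Alexandrov spaces the implication is due to Petrunin [P] and Zhang–Zhu [ZZ].

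The previous Lorentzian results known to me presuppose a manifold or a warped product.

- For smooth spacetimes the implication follows from Beran–Kunzinger–Ohanyan–Rott [BKOR] together with McCann [M] or Mondino–Suhr [MoS].
- Calisti–Ketterer–Sämann [CKS] proved the weaker measure contraction property for suitable warped products over CD spaces. See also [K].
- Synthetic Ricci bounds are known for Lipschitz metrics with distributional Ricci bounds [BSC] and for certain $C^0$ limits of smooth metrics [MRS].

We treat general spaces. The main tools are the angle monotonicity and first variation formula of Barrera, Montes de Oca and Solis [BMS]. Monotonicity was found independently by Beran and Sämann [BS].

### Setting

Throughout, $X$ is a connected, globally hyperbolic Lorentzian length space with proper background metric. It is *regular*, meaning that maximizers between chronologically related points are timelike.

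We assume that $X$ has timelike curvature bounded below by $K\in\mathbb R$ in the local sense of [KS]: in small timelike triangles, $\tau(y,z)\le\bar\tau(\bar y,\bar z)$ for points $y,z$ on the sides. For a smooth $n$-dimensional spacetime, this sign convention gives $\mathrm{Ric}(v,v)\ge-(n-1)K$ on unit timelike vectors.

We use the following facts from [KS, BS]. The function $\tau$ is finite and continuous, chronological diamonds form a basis of the topology, maximizers exist, and timelike maximizers do not branch. A *geodesic* is a timelike maximizer parametrized proportionally to $\tau$.

A *patch* is a diamond $W=I(o_1,o_1^*)$ together with points $o\ll o_1\ll o_1^*\ll o^*$ such that $J(o,o^*)$ lies in a comparison neighbourhood and $|K|\tau(o,o^*)^2\le1/4$. Put $T=\tau(o,\cdot)$. The *null distance* [SV] on $W$ is
$$d(x,y)=\inf\sum_i|T(x_{i+1})-T(x_i)|,$$
taken over finite chains from $x$ to $y$ in $W$ whose consecutive points are chronologically related. Balls, Lipschitz maps and Hausdorff measures refer to $d$. A pair $x\ll y$ in $W$ is *$\Lambda$-steep* if $d(x,y)\le\Lambda\tau(x,y)$.

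Lemma 4 shows that all patches have the same Hausdorff dimension, which we call $\dim X$.

### Results

**Theorem A.** Suppose $n=\dim X<\infty$. Then $n$ is an integer, and $X$ has an open dense subset of full $\mathcal H^n$-measure which is a Lipschitz $n$-manifold. On this subset $\tau$ determines a Lorentzian metric almost everywhere. Its volume $\mathfrak m$ is a Radon measure on $X$ with full support.

Intrinsically, $\mathfrak m$ is the measure of McCann–Sämann [McS] computed using only $\Lambda$-steep diamonds, for any sufficiently large $\Lambda$. I make no claim about the measure computed with all diamonds.

Let $\mathrm{sn}_K$ solve $\mathrm{sn}''=K\,\mathrm{sn}$ with $\mathrm{sn}(0)=0$ and $\mathrm{sn}'(0)=1$. For real $N\ge n$ with $N>1$, put
$$K_N=\frac{(n-1)K}{N-1},\qquad \beta_t(\ell)=t^{1/N}\Big(\frac{\mathrm{sn}_{K_N}(t\ell)}{\mathrm{sn}_{K_N}(\ell)}\Big)^{1-1/N}.$$
These are the usual distortion coefficients for Ricci bound $-(n-1)K$ and dimension $N$.

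Fix $q\in(0,1)$. Following [CM1], a coupling $\pi$ of $\mu_0,\mu_1$ is *timelike $q$-dualising* if it maximizes $\int\tau^q$ among causal couplings, is concentrated on chronological pairs, and $\tau^q$ is bounded on the product of the supports by a sum of functions in $L^1(\mu_0)$ and $L^1(\mu_1)$.

For a geodesic $a:[0,1]\to X$ write $e_t(a)=a_t$ and $\ell_a=\tau(a_0,a_1)$.

**Theorem B.** Suppose $n=\dim X<\infty$, and let $N\ge n$, $N>1$. Let $\pi$ be a timelike $q$-dualising coupling of probability measures $f_0\mathfrak m$ and $f_1\mathfrak m$. Let $\eta$ be any measure on geodesics with $(e_0,e_1)_\#\eta=\pi$. Then for each $t\in(0,1)$ the measure $(e_t)_\#\eta$ has a density $f_t$, and for $\eta$-a.e. $a$,
$$f_t(a_t)^{-1/N}\ge\beta_{1-t}(\ell_a)f_0(a_0)^{-1/N}+\beta_t(\ell_a)f_1(a_1)^{-1/N}.\tag{1}$$
Consequently $(X,\mathfrak m)$ satisfies both $\mathsf{TCD}^e_q(-(n-1)K,N)$ of [CM1] and $\mathsf{TCD}_q(-(n-1)K,N)$ of Braun [B].

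**Theorem C.** If some Radon measure of full support on $X$ satisfies $\mathsf{TCD}^e_q(k,N)$ or $\mathsf{TCD}_q(k,N)$ with $N<\infty$, then $\dim X\le N$.

Thus the dimension hypothesis cannot be dropped. Spaces of constant curvature show that the Ricci constant is sharp.

Section 3 adapts ideas from Alexandrov geometry: the distance charts of Burago–Gromov–Perelman [BGP], Plaut's straight points, and the almost-everywhere regularity of Otsu–Shioya. I understand that Lorentzian distance charts have also been announced by Beran, Harvey, Rott and Sämann, but I know of no written account.

The proof of Theorem B differs from Petrunin's. It uses no parallel transport, second variation formula or second-order differentiability. We blow up around one transport geodesic and deduce the Raychaudhuri inequality from angle monotonicity.

## 2. Comparison estimates

In Sections 2 and 3 we fix a patch and work in $J(o,o^*)$. "Related" means chronologically related, and $|xy|=\tau(x,y)+\tau(y,x)$. Write $\mathrm{sn}=\mathrm{sn}_K$ and $\mathrm{md}(r)=\int_0^r\mathrm{sn}$.

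For pairwise related $x,y,z$, with $s=|xy|$ and $t=|xz|$, the comparison angle $\theta=\theta_x(y,z)\ge0$ is defined by
$$\mathrm{md}|yz|=\mathrm{md}(s\pm t)\pm\mathrm{sn}(s)\,\mathrm{sn}(t)(\cosh\theta-1).\tag{2}$$
The upper signs apply when $x$ is the middle vertex.

Let $\gamma$ be a unit speed geodesic, let $\psi''=1+K\psi$, and put $H(r)=\mathrm{md}|y\gamma(r)|-\psi(r)$. Comparison between a vertex and the opposite side says that
$$H(r_2)\,\mathrm{sn}(r_3-r_1)\le H(r_1)\,\mathrm{sn}(r_3-r_2)+H(r_3)\,\mathrm{sn}(r_2-r_1)\tag{3}$$
for $r_1<r_2<r_3$ in the closure of the set where $\gamma(r)$ is related to $y$. In particular, $\mathrm{md}|y\gamma(r)|$ is convex on intervals where it is positive.

**Angle monotonicity** [BMS, BS]. Let $\alpha,\beta$ be geodesics issuing from $x$. On related pairs, $\theta_x(\alpha(s),\beta(t))$ is nonincreasing in $(s,t)$ if the time orientations agree, and nondecreasing if they differ.

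Its limit at $(0,0)$ is the angle $\angle(\alpha,\beta)$. So $\angle\ge\theta$ in the first case and $\angle\le\theta$ in the second. By (2) and continuity, time separations across a hinge are at least those across the model hinge. We write $\angle_x(y,z)$ for the angle between chosen geodesics from $x$ to $y$ and $z$.

**Lemma 1.** The angle is a finite pseudometric on geodesics issuing from $x$ in either time direction. The two halves of a geodesic make angle zero. If $\gamma$ is a future directed unit speed geodesic in $I(p,p^*)$, then at interior points of differentiability
$$\tfrac{d}{dr}\tau(p,\gamma(r))=\cosh\angle(\gamma,p),\qquad-\tfrac{d}{dr}\tau(\gamma(r),p^*)=\cosh\angle(\gamma,p^*).\tag{4}$$
The ratio of these two numbers lies in $[e^{-\theta},e^{\theta}]$, where $\theta=\theta_{\gamma(r)}(p,p^*)$.

*Proof.* The triangle inequality for equal orientations is [BS, Theorem 3.1]. Up to time reversal, it remains to treat future directed $\alpha,\alpha'$ and past directed $\beta$.

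First we show $\angle(\alpha',\beta)\le\angle(\alpha',\alpha)+\angle(\alpha,\beta)$. Suppose $\angle(\alpha,\alpha')<\omega<\omega':=\angle(\alpha',\beta)$. In the Minkowski plane take future unit vectors $v_0,v,v'$ of rapidities $0,\omega'-\omega,\omega'$. Choose $r,s,t>0$ so that $tv'$ is the midpoint of $-rv_0$ and $sv$. Apply hinge comparison and the reverse triangle inequality to $\beta(\lambda r)\ll\alpha'(\lambda t)\ll\alpha(\lambda s)$. Letting $\lambda\to0$ gives $\angle(\alpha,\beta)\ge\omega'-\omega$, as required.

Next let $x'$ be an interior point of $\beta$, and let $\beta^+,\beta^-$ be the future and past halves of $\beta$ at $x'$. For a future geodesic $\sigma$ from $x'$, compare the one-sided derivatives of the convex function $\mathrm{md}|\sigma(t)\beta(\cdot)|$ at $x'$ and let $t\to0$. This gives the adjacent angle inequality $\angle(\sigma,\beta^+)\le\angle(\sigma,\beta^-)$ of [BMS]. Hence, for related $y\in\alpha$, $y'\in\alpha'$ and for $z\in\beta^-$,
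$$\theta_{x'}(y,y')\le\angle_{x'}(y,\beta^+)+\angle_{x'}(\beta^+,y')\le\theta_{x'}(y,z)+\theta_{x'}(z,y').$$
Let $x'\to x$, and then $y,y',z\to x$. We obtain $\angle(\alpha,\alpha')\le\angle(\alpha,\beta)+\angle(\beta,\alpha')<\infty$.

The two halves of a geodesic have comparison angle zero, so they make the same angle with any other geodesic. Hinge comparison therefore gives smooth lower supports for the functions in (4), with the stated derivatives. The last claim follows from the triangle inequality. ∎

Put $T^*=\tau(\cdot,o^*)$. Since $\theta_y(o,o^*)$ is bounded on $W$, the increments of $T$ and $-T^*$ along geodesics in $W$ are comparable. Likewise, near any $x\gg p$, the increments of $\tau(p,\cdot)$ are comparable to those of $-T^*$, and hence of $T$.

The function $T$ is $1$-Lipschitz, $d$ is bounded, and $d(x,y)=T(y)-T(x)$ for $x\ll y$. Consequently
$$x\ll y',\quad y\ll x',\quad d(x,x'),d(y,y')\le\varepsilon\quad\Longrightarrow\quad d(x,y),d(x',y')\le3\varepsilon,\tag{5}$$
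because $d(x,y')+d(y,x')\le2\varepsilon$.

**Lemma 2.**

(a) Geodesics $[0,1]\to W$ are uniformly Lipschitz. In particular, pairs on a geodesic of length at least $\ell_0$ are $C/\ell_0$-steep.

(b) For each $\Lambda$ there are $c,C>0$ with the following property. If $x\ll z$ is $\Lambda$-steep and $r=\tau(x,z)$, then $\tau(\cdot,z)$ is positive and $C$-Lipschitz on $B(x,cr)$, and so is $\tau(x,\cdot)$ on $B(z,cr)$.

*Proof.* (a) Along the geodesic, $\mathrm{md}\,T$ is convex, increasing and bounded, so its derivative is bounded on $[0,\frac12]$. On $[\frac12,1]$ use $T^*$.

(b) Where $d(x,y)\le r$ and $\tau(y,z)\ge r/2$, formula (2) bounds $\theta_y(o,z)$ in terms of $\Lambda$. Along geodesics in this region, Lemma 1 bounds the variation of $\tau(\cdot,z)$ by $C$ times that of $T$. For small $c$, continuity shows that a geodesic zigzag in $B(x,3cr)$ cannot leave the region: each of its points is reached from $x$ by a zigzag of length less than $3cr$. Almost minimizing zigzags between points of $B(x,cr)$ lie in $B(x,3cr)$, which proves the first claim. The second is symmetric. ∎

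By (b), every diamond containing $x$ contains a ball about $x$. Conversely, small diamonds have small diameter. So $d$ is a metric inducing the topology of $W$. Comparing with $\tau(p,\cdot)$ for a nearby $p$ shows that the metrics of two patches are locally bi-Lipschitz equivalent on their overlap.

**Lemma 3.** Let $\alpha,\alpha':[0,1]\to W$ be geodesics from $x$ with the same orientation and lengths $\ell,\ell'\ge\ell_0$. For $0<\lambda\le\frac12$,
$$d(\alpha_1,\alpha'_1)\le C(\ell_0)\min\big\{|\ell-\ell'|+\angle(\alpha,\alpha'),\ d(\alpha_\lambda,\alpha'_\lambda)/\lambda\big\}.$$

*Proof.* Assume the geodesics are future directed. Let $\varepsilon$ exceed one of the two quantities. We may assume $\varepsilon$ is small.

In the second case, Lemma 2 gives $|\ell-\ell'|\le C\varepsilon$ and $\alpha'_\lambda\ll\alpha_{\lambda(1+C\varepsilon)}$. By (2), this pair has comparison angle $O(\varepsilon)$ at $x$.

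In both cases, monotonicity gives $\theta_x(\alpha'_s,\alpha_1)\le C\varepsilon$ as $s$ increases to $s_0=\sup\{s:\alpha'_s\ll\alpha_1\}$. If $s_0<1$, then $\tau(\alpha'_{s_0},\alpha_1)=0$, and (2) gives $|\ell-s_0\ell'|\le C\varepsilon$. Thus $\alpha'_{1-C\varepsilon}\ll\alpha_1$. Exchange $\alpha$ and $\alpha'$ and apply (5). ∎

## 3. Dimension, charts and volume

**Lemma 4.** If $x,y\in W$ are related, then $y$ has a neighbourhood $V$ such that
$$\mathcal H^k(B(x',r))\ge(cr)^k\,\mathcal H^k(V)\tag{6}$$
for all $k$, all $x'$ near $x$ and all small $r$. All nonempty open subsets of all patches have the same Hausdorff dimension.

*Proof.* Join $x'$ to each point of $V$ by a geodesic $\alpha$. By Lemmas 2 and 3, $\alpha_\lambda\mapsto\alpha_1$ is a $C/\lambda$-Lipschitz map from a subset of $B(x',C\lambda)$ onto $V$. This proves (6).

It follows that $\inf_r\dim B(x,r)\ge\dim V\ge\inf_r\dim B(y,r)$. By symmetry, equality holds. Now use chains, countable covers and connectedness. ∎

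From here until the proof of Theorem C, assume $n=\dim X<\infty$.

Call $p\ll x$ *$\delta$-straight at $x$* if $\theta_x(p,p^*)<\delta$ for some $p^*\in W$ with $x\ll p^*$. This is an open condition. Let $Z_{p,\delta}$ be the set of $x\in I^+(p)\cap W$ where it fails. This set contains no interior point of a geodesic from $p$, so it is nowhere dense.

Fix a countable dense set $P\subset W$ and put
$$R=W\setminus\bigcup_{p\in P,\ j\in\mathbb N}Z_{p,1/j}.$$
The set $R$ is Borel, and it is dense by Baire's theorem.

**Lemma 5.** If $p,p'$ are $\delta$-straight at $x$, then $|\angle_y(p,p')-\angle_x(p,p')|\le5\delta$ for all $y$ near $x$ and any choice of geodesics from $y$.

*Proof.* Take points $z,z',z^*\ne x$ on the geodesics from $x$ to $p,p',p'^*$. By monotonicity, $\theta_x(z,p^*)$, $\theta_x(z',p'^*)$ and $\theta_x(p',z^*)$ are less than $\delta$. So for $y$ near $x$,
$$\angle_y(p,z)<2\delta,\qquad\angle_y(p',z')<2\delta,\qquad\angle_y(p',z^*)<\delta.$$
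If $z,z'$ are related, it follows that
$$\theta_y(z,z')-4\delta\le\angle_y(p,p')\le\theta_y(z,z^*)+3\delta.$$
Choose the three points so close to $x$ that $\theta_x(z,z')>\angle_x(p,p')-\delta$ and $\theta_x(z,z^*)<\angle_x(p,p')+\delta$. The claim follows since comparison angles are continuous. ∎

For $x\in R$, define the symmetric kernel $G_x(p,p')=\cosh\angle_x(p,p')$ on $P\cap I^-(x)$. It does not depend on the choice of geodesics, and its entries are continuous on $R$.

**Lemma 6.** For $x\in R$, the kernel $G_x$ has rank $n$. In particular, $n$ is an integer. Moreover, $\mathcal H^n$ is locally finite.

*Proof.* Suppose $G=(G_x(p_i,p_j))_{i,j\le k}$ is invertible, with columns $G_j$. The map $F=(\tau(p_i,\cdot))_{i\le k}$ is Lipschitz near $x$. We claim that it maps each neighbourhood of $x$ onto a neighbourhood of $F(x)$.

Fix a small $\delta$ and corresponding points $p_j^*$. From any $y$ near $x$ we can move towards $p_j^*$ or $p_j$. By Lemmas 1 and 5, the $F$-velocity is $\pm G_j+O(\delta)$. The $d$-speed is bounded independently of $\delta$, since $T$ and $F_1$ have comparable increments. The $G_j$ span $\mathbb R^k$. So there is $c>0$ such that, whenever $F(y)\ne v$, one of these moves strictly decreases
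$$|F(y)-v|+c\,d(x,y).$$
Minimize this function over a small compact ball about $x$. For $v$ near $F(x)$ the minimizer is interior, so it solves $F(y)=v$. This proves the claim, and hence $k\le n$. Thus $G_x$ has rank at most $n$.

Now let $k$ be the rank, and choose $G$ as above. Put $g(v)=v^{\mathsf T}G^{-1}v$ and $w(p)=(G_x(p,p_i))_i$. Then $G_x(p,p')=w(p)^{\mathsf T}G^{-1}w(p')$, so
$$\angle_x(p,p')^2\le2G_x(p,p')-2=-g(w(p)-w(p')).$$
Let $V$ be open with compact closure in $I^-(x)\cap W$. The map $\Phi(p)=\tau(p,x)w(p)$ is bounded on $P\cap V$, because $\angle_x(p,p_i)\le\theta_x(p,o^*)+\theta_x(p_i,o^*)$. Also $g(\Phi(p))=\tau(p,x)^2$. Lemma 3 therefore gives $d(p,p')\le C|\Phi(p)-\Phi(p')|$ on $P\cap V$.

Hence $V$ is covered by $O(r^{-k})$ balls of radius $r$. So $n\le k$ and $\mathcal H^n(V)<\infty$. Such sets $V$ cover $W$ as $x$ ranges over $R$. ∎

**Proposition 7.** Let $x\in R$. Choose $p_1,\dots,p_n$ with $G$ invertible, and define $F$ and $g$ as above.

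(a) The map $F$ is a bi-Lipschitz homeomorphism from a neighbourhood of $x$ onto an open subset of $\mathbb R^n$. The form $g$ has signature $(+,-,\dots,-)$, and
$$\tau(y,z)=\tau_g(Fz-Fy)+o(|Fz-Fy|)\qquad(y,z\to x).\tag{7}$$
Here $\tau_g=\sqrt g$ on the component $\mathcal C$ of $\{g>0\}$ containing $G_1$, and $\tau_g=0$ elsewhere.

(b) If $a$ is a future geodesic with $a_t=x$, there is a unit vector $u\in\mathcal C$ with the following property. Whenever geodesics $b^j$ converge uniformly to $a$ and $s_j\to0$,
$$\big(F(b^j_{t+s_j})-F(b^j_t)\big)/s_j\to\ell_a u.$$
The endpoints $t=0,1$ are allowed.

*Proof.* **Velocities.** Fix a small $\delta$. Let $\gamma$ be a future unit speed geodesic in a sufficiently small diamond about $x$. Let $w=(F\circ\gamma)'$ at a point $y$ where this derivative exists.

Choose $p\in P$ so close to an earlier point of $\gamma$ that $\theta_y(p,p^*)<\delta$ for a later point $p^*$ of $\gamma$. Then $\angle_y(p,\gamma)<\delta$. For $y'\in R$ near $y$, Lemmas 1 and 5 give $G_{y'}(p,p_i)=w_i(1+O(\delta))$. The matrix of $G_{y'}$ on $p,p_1,\dots,p_n$ is singular by Lemma 6. Its Schur complement therefore vanishes, which gives
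$$g(w)=1+O(\delta)|w|^2.$$

Along $\gamma$, convexity of $\mathrm{md}\,\tau(p_i,\cdot)$ shows that $w_i$ is increasing up to a factor $1+O(\delta)$. Similarly, $-\frac d{dr}\tau(\gamma,p_i^*)$ is decreasing up to such a factor. The ratio of these two functions is $1+O(\delta)$ by Lemma 1. So each $w_i$ is constant along $\gamma$ up to a factor $1+O(\delta)$. Integrating, we obtain
$$\tau(y,z)^2=g(Fz-Fy)+o(|Fz-Fy|^2)\qquad(y\ll z,\ \ y,z\to x).\tag{8}$$

**Bi-Lipschitz property.** Suppose $y,z\to x$ along a sequence with $\varepsilon=d(y,z)>0$ and $|Fy-Fz|=o(\varepsilon)$. After swapping, assume $y\not\ll z$. Let $\alpha$ be a unit speed geodesic from $y$ to $p_1$, and put $r=\inf\{r':\alpha(r')\ll z\}$.

Then $r=O(\varepsilon)$ by Lemma 2, and $\tau(\alpha(r),z)=0$. Also $Fz-F\alpha(r)=rG_1+o(\varepsilon)$, and $g(G_1)=1$. By continuity (8) applies to this pair, so $r=o(\varepsilon)$. Since $T$ and $F_1$ have comparable increments, both $d(\alpha(r),y)$ and $d(\alpha(r),z)$ are $o(\varepsilon)$. This is a contradiction.

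So $F$ is bi-Lipschitz near $x$. By the claim in Lemma 6, it restricts to a chart.

**Signature and (7).** Work in this chart. Let $z_j\to x$, $\varepsilon_j\downarrow0$ and $v_j\to v\in\mathcal C$. The point at time separation $\varepsilon_j$ from $z_j$ on a geodesic to $p_1$ is $z_j-\varepsilon_j(G_1+o(1))$. Join it to $z_j-\varepsilon_jv_j$ through points $z_j-\varepsilon_jv'$, with $v'$ in a fixed compact subset of $\mathcal C$.

Along this path $\tau(\cdot,z_j)$ starts positive. By (8), it is at least $c\varepsilon_j$ whenever it is positive. Hence $z_j-\varepsilon_jv_j\ll z_j$ for large $j$.

Since $F_1$ increases along chronological pairs, $-G_1\notin\mathcal C$. Thus $\{g>0\}$ is disconnected, and the nondegenerate form $g$ has exactly one positive direction. The same monotonicity of $F_1$ excludes limit directions in $-\mathcal C$ for chronological pairs. Together with (8), these facts give (7).

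**Part (b).** The velocities $w$ are almost constant. So the difference quotient in (b) agrees, up to relative error $O(\delta)$, with the quotient over a fixed short interval depending only on $\delta$. The latter converges to the corresponding quotient for $a$. Letting $\delta\to0$ gives a limit independent of the sequences. By (7), it is $\ell_a$ times a unit vector of $\mathcal C$. ∎

After shrinking the chart, the proposition holds at all its points $y\in R$, with the same $F$ and with $g_y=(G_y(p_i,p_j))^{-1}$.

Formula (7) implies that, under rescaling at such a point, the chronological and causal relations converge to those of $g_y$ away from the light cone. Indeed, pairs with timelike limit are eventually chronological. Conversely, move the past point of a causal pair slightly backwards along a geodesic to $p_1$. The reverse triangle inequality and (7) then show that the original pair has a causal limit.

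Let $\omega_n$ be the volume of a Minkowski $n$-diamond with unit time separation. Let $\mathcal V_\Lambda$ be the Carathéodory measure on $W$ obtained from covers by small $\Lambda$-steep diamonds $J(y,z)$ with weights $\omega_n\tau(y,z)^n$.

**Proposition 8.** We have $\mathcal H^n(W\setminus R)=0$. For all large $\Lambda$, we have $\mathcal V_\Lambda\le C\mathcal H^n$, and $\mathcal V_\Lambda=|\det g|^{1/2}dF$ in every chart.

*Proof.* Applying (6) with $V$ inside a chart gives $\mathcal H^n(B(x,r))\ge cr^n$, locally uniformly in $x$.

Let $x\in Z_{p,\delta}$, and let $x_h$ lie on a geodesic from $p$ to $x$ with $\tau(x_h,x)=h$. For $y\in B(x_h,ch)$, Lemma 2 gives
$$\tau(p,x)-\tau(p,y)-\tau(y,x)\le Cch.$$
For small $c$, independent of $h$, (2) then gives $\theta_y(p,x)<\delta$. So the complement of $Z_{p,\delta}$ has positive upper $n$-density at every point of $Z_{p,\delta}$. But a Borel set of locally finite $\mathcal H^n$-measure has density zero at $\mathcal H^n$-almost every point outside it [F, 2.10.19]. Hence $\mathcal H^n(Z_{p,\delta})=0$.

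Move from any $x\in W$ for time $Cr$ towards $o$ and towards $o^*$. By Lemma 2, for small $r$ this produces a $\Lambda_0$-steep diamond containing $B(x,r)$ and contained in $B(x,C'r)$. The constants depend only on $W$. Thus $\mathcal V_\Lambda\le C\mathcal H^n$ for $\Lambda\ge\Lambda_0$.

Put $\nu=|\det g|^{1/2}dF$. By (7) and the continuity of $g$ on $R$, $\Lambda$-steep diamonds shrinking to a point of $R$ satisfy
$$\nu(J(y,z))=(1+o(1))\,\omega_n\tau(y,z)^n.$$
So, given $\delta$, each point of $R$ in the chart has a neighbourhood on which $\mathcal V_\Lambda\ge(1-\delta)\nu$. Vitali's covering theorem, applied to the diamonds just constructed, gives $\mathcal V_\Lambda\le(1+\delta)\nu$ there. Both measures vanish off $R$, so they agree. ∎

Steepness in two patches is locally comparable, and $\mathcal V_\Lambda$ is independent of large $\Lambda$. The measures therefore agree on overlaps and define $\mathfrak m$. It is locally finite and has the same null sets as $\mathcal H^n$. **This proves Theorem A.**

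## 4. Radar coordinates and transport

Let $\gamma$ be a future unit speed geodesic defined near $0$. The *radar coordinates* $(\xi,\rho)$ of a point $y$ near $\gamma(0)$ are defined by
$$\xi-\rho=\sup\{r:\gamma(r)\ll y\},\qquad\xi+\rho=\inf\{r:y\ll\gamma(r)\}.$$
By Lemma 2, $|\xi|+\rho$ is comparable to $d(\gamma(0),y)$.

**Lemma 9.** Suppose $\gamma([-r_0,r_0])\subset W$, and fix $0<r\le r_0$. For $y$ close enough to $\gamma(0)$, depending only on $W,r,r_0$,
$$|y\gamma(\pm r)|=r\mp\xi-\frac{\rho^2}{2r}+O(\xi^2+\rho^2).$$
The implied constant depends only on $W$ and $r_0$. The lower bound holds at any fixed parameter for which $\gamma$ stays in $W$, with a constant depending only on $W$.

*Proof.* If $\rho=0$, then $y=\gamma(\xi)$ and there is nothing to prove. Otherwise, use in (3) the solution
$$\psi_{\xi,\rho}(r)=\frac{\mathrm{md}(r-\xi)-\mathrm{md}\,\rho}{\mathrm{sn}'(\rho)}.$$
Then $H(\xi\pm\rho)=0$, so $H\ge0$ outside $[\xi-\rho,\xi+\rho]$. Taylor expansion gives the lower bounds.

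Combining these bounds at $\pm r_0$ with $|y\gamma(-r_0)|+|y\gamma(r_0)|\le2r_0$ gives $H(\pm r_0)\le C\rho^2$. By (3) again, $0\le H(\pm r)\le Cr\rho^2$. Since $\mathrm{md}'(r)$ is comparable to $r$, the expansion follows. ∎

For $x\ll y$ and $s<t$, define the action
$$S_{s,t}(x,y)=-\tfrac1q(t-s)^{1-q}\tau(x,y)^q.$$
For $x\ll y\ll z$ and $s<r<t$ we have $S_{s,t}(x,z)\le S_{s,r}(x,y)+S_{r,t}(y,z)$. Equality holds exactly when $y$ is the time-$r$ point of a geodesic $[s,t]\to X$ from $x$ to $z$.

Let $a$ be a geodesic of speed $\ell$. Take radar coordinates along $\gamma(r)=a_{t+r/\ell}$, and put
$$Q=Q_t(a;y)=\ell^{q-2}\big((1-q)\xi^2+\rho^2\big).$$
For fixed small $h$ and $y$ close enough to $a_t$, Lemma 9 gives
$$\begin{aligned}
S_{t-h,t}(a_{t-h},y)&=-\tfrac hq\ell^q-\ell^{q-1}\xi+Q\big(\tfrac1{2h}+O(1)\big),\\
S_{t,t+h}(y,a_{t+h})&=-\tfrac hq\ell^q+\ell^{q-1}\xi+Q\big(\tfrac1{2h}+O(1)\big).
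\end{aligned}\tag{9}$$
The $O(1)$ terms are bounded independently of $h$. Their upper bounds remain uniform as $t$ approaches an endpoint of $a$. When the two lines are added, even with different values of $h$, the terms linear in $\xi$ cancel.

### Tubes

Call a set of geodesics $[0,1]\to X$ *monotone* if
$$\sum_iS_{0,1}(a^i_0,a^{i+1}_1)\ge\sum_iS_{0,1}(a^i_0,a^i_1)$$
for every finite cycle in the set with $a^i_0\ll a^{i+1}_1$ for all $i$.

On a monotone set, **$e_t$ is injective for $0<t<1$.** Indeed, if $a_t=b_t$, the inequality for the cycle $a,b$ forces equality in both triangle inequalities for $S$ through this point. The switched curves are then geodesics, and non-branching gives $a=b$.

A *tube* is a compact monotone set $\Gamma$ with two further properties:

- $a_0\ll b_1$ for all $a,b\in\Gamma$.
- There are $h_0\in(0,\frac12)$ and finitely many patches such that, for each interval $I$ of length at most $2h_0$, one of these patches contains $a(I)$ for all $a\in\Gamma$.

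Any compact monotone set in a small enough uniform neighbourhood of a geodesic is a tube.

Fix a tube. We construct a potential in the manner of Rockafellar and Rüschendorf. Let $\varphi(b)$ be the infimum of
$$\sum_i\big[S_{0,1}(a^i_0,a^{i+1}_1)-S_{0,1}(a_0^{i+1},a_1^{i+1})\big]$$
over chains in $\Gamma$ from a fixed element to $b$. It is finite by monotonicity. Put $\varphi_t(a)=\varphi(a)-t\ell_a^q/q$. For $s<t$ and $a_s\ll b_t$, define the *excess*
$$E_{s,t}(a,b)=S_{s,t}(a_s,b_t)+\varphi_s(a)-\varphi_t(b).$$
It satisfies the same triangle inequality as $S$, and $E_{s,t}(a,a)=0$. Therefore $E_{s,t}(a,b)\ge E_{0,1}(a,b)\ge0$.

The next lemma is a precise form of Mather's shortening principle.

**Lemma 10.** Let $s<t$ lie in a compact interval $I\subset(0,1)$, with $t-s$ small. If $a,b\in\Gamma$ are close enough, depending on $s,t$, then
$$2(t-s)E_{s,t}(a,b)=(1+O(t-s))\,Q_t(a;b_t)=(1+O(t-s))\,Q_s(b;a_s).\tag{10}$$
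The constants depend only on $\Gamma$ and $I$. For all $s,t\in(0,1)$, the map $a_s\mapsto a_t$ is bi-Lipschitz on $e_s(\Gamma)$.

*Proof.* Use (9) with $y=b_t$, and put $\Delta=\varphi_t(a)-\varphi_t(b)-\ell_a^{q-1}\xi$. Then
$$E_{t-h,t}(a,b)=\Delta+Q\big(\tfrac1{2h}+O(1)\big),\qquad E_{t,t+h}(b,a)=-\Delta+Q\big(\tfrac1{2h}+O(1)\big).$$
Both are nonnegative. Taking $h$ fixed in terms of $\Gamma$ and $I$ gives $\Delta=O(Q)$. Taking $h=t-s$ then gives the first equality in (10). The second follows from the second formula, applied at time $s$ with $a$ and $b$ exchanged.

Since $\Gamma$ is compact, $e_s$ is a homeomorphism onto its image. The last claim follows by applying (10) on finitely many short intervals. ∎

### The endpoints

Fix $h$ small compared with $h_0$. Let $a,b\in\Gamma$ be close, and put $\ell=\ell_a$ and $\gamma(r)=a_{r/\ell}$. Draw the comparison triangle of $b_0,a_h,a_{h_0}$, and extend its side $\bar a_h\bar a_{h_0}$ backwards, parametrized as $\gamma$ is. Let $(\bar\xi,\bar\rho)$ be the radar coordinates of $\bar b_0$ along this line, and let $\bar Q$ be the corresponding value of $Q$. These quantities tend to zero as $b\to a$.

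By construction, $\mathrm{md}\,\tau(b_0,\gamma(r))=\psi_{\bar\xi,\bar\rho}(r)$ at $r=\ell h$ and $r=\ell h_0$. So the second line of (9) holds with $t=0$ and $\bar\xi,\bar Q$, for both durations $h$ and $h_0$. Subtracting, and using $E\ge0$, we get
$$\begin{aligned}
\bar Q\big(\tfrac1{2h}-C\big)&\le E_{0,h}(b,a)-E_{0,h_0}(b,a)\\
&\le E_{0,h}(b,a)+E_{h,h_0}(a,b)\le Q_h(b;a_h)\big(\tfrac1{2h}+C\big).
\end{aligned}$$
The last step uses only the upper bounds in (9), along $b$. Thus, with $C$ independent of $h$,
$$\bar Q\le(1+Ch)\,Q_h(b;a_h).\tag{11}$$

Inequality (3) at $r<\ell h<\ell h_0$ gives
$$\mathrm{md}\,\tau(b_0,\gamma(r))\ge\psi_{\bar\xi,\bar\rho}(r)\tag{12}$$
as long as $b_0\ll\gamma(r)$. By continuity, this relation and (12) both hold for $\max(0,\bar\xi+\bar\rho)<r\le\ell h$.

In particular, $b_0\ll a_{C\varepsilon}$ for $\varepsilon=d(a_h,b_h)>0$. Exchanging $a,b$ and using (5) gives $d(a_0,b_0)\le C\varepsilon$. Together with Lemma 10, this shows that **$a_t\mapsto a_0$ is Lipschitz for every $t\in(0,1)$.** The same arguments apply at the other endpoint.

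## 5. The Jacobian inequality

Let $\eta$ be a finite measure on a tube $\Gamma$ whose endpoint marginals are absolutely continuous with respect to $\mathfrak m$. The Lipschitz map $a_t\mapsto a_0$ sends null sets to null sets. So every $(e_t)_\#\eta$ has a density $f_t$.

Fix a countable dense set $D\subset(0,1)$. Up to a null set, split $\Gamma$ into countably many compact pieces whose midpoints lie in a single chart, and work with one piece. Through $a\mapsto F(a_{1/2})$, identify $\Gamma$ with a compact subset of $\mathbb R^n$. Then $\eta$ has a Lebesgue density $\bar f$.

By the theorems of Lebesgue and Rademacher, $\eta$-almost every $a$ has the following properties.

- It is a density point of $\Gamma$, and $\bar f(a)>0$.
- For every $t\in D\cup\{0,1\}$, Proposition 7 applies at $a_t$, in a chart from a fixed countable atlas.
- In that chart, $e_t$ has a differential $L_t$ at $a$ relative to $\Gamma$. For $t\in D$ it is invertible, by Lemma 10.

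Put $\mathcal J_t=|\det L_t|\,|\det g_{a_t}|^{1/2}$. The area formula gives, almost everywhere,
$$f_t(a_t)\mathcal J_t=\bar f(a)\quad(t\in D),\qquad f_t(a_t)\mathcal J_t\ge\bar f(a)\quad(t=0,1).\tag{13}$$
Fix such an $a$, and write $\ell=\ell_a$.

**Proposition 11.** There are positive continuous functions $j_1,j_2$ on $[0,1]$ such that, in distributions on $(0,1)$,
$$j_1''\le0,\qquad j_2''\le K_N\ell^2j_2.$$
Moreover, $\mathcal J_t=j_1(t)j_2(t)^{N-1}$ for $t\in D$, and $\mathcal J_t\le j_1(t)j_2(t)^{N-1}$ for $t=0,1$.

*Proof.* **Step 1: a curve of Euclidean metrics.** For $t\in D\cup\{0,1\}$, let $u_t$ be the unit velocity of $a$ from Proposition 7(b). For $v\in\mathbb R^n$ put
$$\xi_t(v)=g(L_tv,u_t),\qquad\rho_t(v)^2=\xi_t(v)^2-g(L_tv),\qquad A_t=\ell^{q-2}\big((1-q)\xi_t^2+\rho_t^2\big).$$
Thus $\xi_t(v),\rho_t(v)$ are the Minkowski radar coordinates of $L_tv$. We identify quadratic forms with symmetric matrices. Then $A_t$ is positive definite for $t\in D$, and
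$$\det A_t=(1-q)\,\ell^{n(q-2)}\mathcal J_t^2.$$

Let $\varepsilon\to0$ along a sequence. Say that a sequence $b\in\Gamma$ has *label* $v$ if $(b-a)/\varepsilon\to v$. Every $v$ is a label, since $a$ is a density point.

Let $b,b'$ have labels $v,v'$, and let $t\in D$. By Proposition 7, after rescaling at $a_t$, the geodesic $b$ converges to the line $L_tv+\mathbb Ru_t$ and the chronological relations converge. Hence
$$\varepsilon^{-2}Q_t(b;b'_t)\to A_t(v'-v).$$
By (10), $A_t=(1+O(t-s))A_s$ locally. So $A$ extends to a locally Lipschitz curve of positive definite forms on $(0,1)$. Moreover, for nearby $s<t$ in $D$, every limit point of $2\varepsilon^{-2}E_{s,t}(b,b')$ has the form
$$(1+O(t-s))\,M_{s,t}^{-1}(v'-v),\qquad\text{where } M_{s,t}=\int_s^tA_r^{-1}\,dr.\tag{14}$$
Here $M_{s,t}^{-1}(\cdot)$ denotes the quadratic form of $M_{s,t}^{-1}$.

**Step 2: geodesics from a point.** Fix $s<t$ in $D$, in a compact subinterval of $(0,1)$, with $t-s$ small. Let $b$ have label $v$. Let $\sigma:[s,t]\to X$ be a geodesic from $a_s$ to $b_t$. It need not belong to the transport. We claim that, along a subsequence and for every $r\in D\cap(s,t)$,
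$$\frac{F(\sigma_r)-F(a_r)}\varepsilon\to L_rv_r,\qquad v_r=M_{s,r}M_{s,t}^{-1}v.\tag{15}$$

Any limit point of $\sigma_r$ is an intermediate point of $a_s$ and $a_t$. Since $a$ extends beyond $a_s$, non-branching gives $\sigma_r\to a_r$. With $t'=2t-s$, the triangle inequality gives
$$S_{s,r}(a_s,\sigma_r)+S_{r,t'}(\sigma_r,a_{t'})\le S_{s,t}(a_s,b_t)+S_{t,t'}(b_t,a_{t'}).$$
Apply (9) to both sides. Since $t-s$ is small, we get $Q_r(a;\sigma_r)=O(\varepsilon^2)$. By a diagonal argument the limits in (15) exist for some vectors $v_r$. It remains to identify them.

Take a partition $s=r_0<\dots<r_k=t$ in $D$, of mesh $h$. Put $v_s=0$ and $v_t=v$. Choose $b^i\in\Gamma$ with labels $v_{r_i}$, where $b^0=a$ and $b^k=b$. Then $d(b^i_{r_i},\sigma_{r_i})=o(\varepsilon)$.

Subdivide $\sigma$ at the $r_i$ and at the midpoints between them. Replace each vertex $\sigma_{r_i}$ by $b^i_{r_i}$. By (9) along $\sigma$, the linear terms cancel, so the total action changes by $o(\varepsilon^2)$. Removing the midpoints does not increase the action. The potentials telescope, and we obtain
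$$\sum_iE_{r_i,r_{i+1}}(b^i,b^{i+1})\le E_{s,t}(a,b)+o(\varepsilon^2).\tag{16}$$
On the other hand, $E_{s,t}(a,b)$ is at most the corresponding sum for any other choice of intermediate labels.

For positive definite matrices $M_i$,
$$\min\Big\{\sum_iM_i^{-1}(w_i):\sum_iw_i=w\Big\}=\Big(\sum_iM_i\Big)^{-1}(w),$$
and the unique minimizer is $w_i=M_i(\sum_jM_j)^{-1}w$. Bound the right side of (16) using the minimizing labels, and apply (14) to all terms. If $r$ belongs to the partition, we get
$$M_{s,r}^{-1}(v_r)+M_{r,t}^{-1}(v-v_r)\le(1+O(h))\,M_{s,t}^{-1}(v).$$
Let $h\to0$. Uniqueness of the minimizer proves (15).

**Step 3: angle monotonicity.** Let $(\xi,\rho)$ be the radar coordinates of $\sigma_r$ along $a$ at time $r$. By Lemma 9,
$$\tau(a_s,\sigma_r)=\ell(r-s)+\xi+O(\varepsilon^2).$$
The left side is proportional to $r-s$. Hence
$$\xi_r(v_r)=\frac{r-s}{t-s}\,\xi_t(v).\tag{17}$$

Next consider the comparison angle at $a_s$ between $\sigma_r$ and the point $a_{r+(\xi+\rho)/\ell}$. This pair is a limit of related pairs and has time separation zero. By (2), the angle is $\rho/\mathrm{sn}(\ell(r-s))+o(\varepsilon)$. By angle monotonicity, it is at least the corresponding angle at time $t$. Hence
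$$\rho_r(v_r)\ge\frac{\mathrm{sn}(\ell(r-s))}{\mathrm{sn}(\ell(t-s))}\,\rho_t(v).\tag{18}$$

Relations (17) and (18) hold for every $v$. The forms $\xi_t^2$ and $\rho_t^2$ have ranks $1$ and $n-1$. Taking determinants therefore gives
$$\sqrt{\det A_r}\;\frac{\det M_{s,r}}{\det M_{s,t}}\ge\frac{r-s}{t-s}\Big(\frac{\mathrm{sn}(\ell(r-s))}{\mathrm{sn}(\ell(t-s))}\Big)^{n-1}\sqrt{\det A_t}.$$
Divide by $(r-s)^n$ and let $r\downarrow s$. We obtain
$$\sqrt{\det A_s\det A_t}\;\det\frac{M_{s,t}}{t-s}\le\Big(\frac{\mathrm{sn}(\ell(t-s))}{\ell(t-s)}\Big)^{n-1}.\tag{19}$$
By continuity, this holds for all nearby $s<t$ in $(0,1)$.

**Step 4: the Raychaudhuri inequality.** Put $Y=\frac12\log\det A$ and $U=\frac12A^{-1}A'$. Then $U$ is locally bounded and $A$-self-adjoint, and $Y'=\operatorname{tr}U$. Let $\langle\cdot\rangle$ denote the average over $[t-h,t+h]$. The logarithm of (19) on this interval reads
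$$\big[Y(t-h)+Y(t+h)-2\langle Y\rangle\big]+\big[\log\det\langle A^{-1}\rangle-\langle\log\det A^{-1}\rangle\big]\le\tfrac23(n-1)K\ell^2h^2+O(h^4).$$
After division by $h^2$, the first bracket converges to $\frac23Y''$ in distributions.

For the second bracket, expand $\log\det$ about $\langle A^{-1}\rangle$. The linear term averages to zero, so the bracket equals
$$\tfrac12\Big\langle\operatorname{tr}\Big[\big(\langle A^{-1}\rangle^{-1}A^{-1}-\mathrm{Id}\big)^2\Big]\Big\rangle+O(h^3).$$
This is $O(h^2)$ locally uniformly. Where $A$ is differentiable, it equals $\frac23h^2\operatorname{tr}U^2+o(h^2)$. By dominated convergence,
$$Y''+\operatorname{tr}U^2\le(n-1)K\ell^2\tag{20}$$
in distributions.

**Step 5: the direction of motion.** As in Sturm's smooth argument [S], we split off the direction of motion. Write the functional $\zeta_t=((1-q)\ell^{q-2})^{1/2}\xi_t$ as a column vector, and put $z_t=A_t^{-1}\zeta_t$. By the definition of $A_t$, the vector $z_t$ has $A_t$-length one.

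By (15) and (17),
$$\frac{M_{s,r}\zeta_r}{r-s}=\frac{M_{s,t}\zeta_t}{t-s}.$$
So $\zeta$ extends to a $C^1$ function on $(0,1)$. Letting $r\downarrow s$ gives $M_{s,t}\zeta_t=(t-s)z_s$, for all nearby $s<t$ by continuity.

Differentiating in $t$ gives $z_t+M_{s,t}\zeta_t'=z_s$. Thus $z$ is $C^1$, and differentiating in $s$ gives $z_s'=-A_s^{-1}\zeta'_t$. Hence $\zeta'$ is constant. Differentiating $\zeta=Az$ now gives $Uz=A^{-1}\zeta'$ almost everywhere. So the function $w=\zeta'\cdot z$ satisfies
$$w=A(Uz,z),\qquad w'=-A(Uz,Uz)\le-w^2.$$

Let $Y_1$ be a primitive of $w$, and put $Y_2=Y-Y_1$. Then $j_1=e^{Y_1}$ is concave. In an $A$-orthonormal basis beginning with $z$,
$$\operatorname{tr}U^2-A(Uz,Uz)\ge\sum_{i,k\ge2}U_{ik}^2\ge\frac{(\operatorname{tr}U-w)^2}{N-1}.$$
So (20) gives $Y_2''+(Y_2')^2/(N-1)\le(n-1)K\ell^2$. That is, $j_2=e^{Y_2/(N-1)}$ satisfies $j_2''\le K_N\ell^2j_2$.

After multiplying $j_1$ by a constant, $\mathcal J_t=j_1j_2^{N-1}$ on $D$. Positive solutions of these differential inequalities have finite limits at $0$ and $1$.

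**Step 6: the endpoints.** Fix a small $h\in D$, and let $b$ have label $v$. By (11), along a subsequence $(\bar\xi,\bar\rho)/\varepsilon$ converges to some $(\hat\xi,\hat\rho)$ with
$$\ell^{q-2}\big((1-q)\hat\xi^2+\hat\rho^2\big)\le(1+Ch)A_h(v).$$
Abbreviate $\xi_0=\xi_0(v)$ and $\rho_0=\rho_0(v)$, and put $\gamma(r)=a_{r/\ell}$. For large fixed $r$, Proposition 7 at $a_0$ gives
$$\varepsilon^{-2}\tau(b_0,\gamma(\varepsilon r))^2\to(r-\xi_0)^2-\rho_0^2.$$
We bound this below by (12). We bound it above using
$$\tau(b_0,\gamma(\varepsilon r))+\ell h-\varepsilon r\le\tau(b_0,a_h)=\ell h-\bar\xi+O(\varepsilon^2).$$
The result is that, for all large $r$,
$$(r-\hat\xi)^2-\hat\rho^2\le(r-\xi_0)^2-\rho_0^2\le(r-\hat\xi)^2.$$
Hence $\xi_0=\hat\xi$ and $\rho_0\le\hat\rho$. Thus $A_0\le(1+Ch)A_h$, and $\mathcal J_0\le j_1(0)j_2(0)^{N-1}$.

Since $\mathcal J_0>0$ by (13), both $j_1(0)$ and $j_2(0)$ are positive. The endpoint $1$ is symmetric. ∎

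## 6. Proofs of Theorems B and C

**Proof of Theorem B.** A timelike $q$-dualising coupling is concentrated on a cyclically monotone set [CM1, Section 2]. So $\eta$ is concentrated on a monotone set of geodesics. By separability and inner regularity, up to a null set this set is a countable disjoint union of tubes of the kind used in Section 5.

Given $t$, choose $D$ containing it, and apply Proposition 11 to each tube. Since $j_2$ is positive on $[0,1]$, Sturm comparison gives $-K_N\ell^2<\pi^2$ and
$$j_2(t)\ge\frac{\mathrm{sn}_{K_N}((1-t)\ell)}{\mathrm{sn}_{K_N}(\ell)}\,j_2(0)+\frac{\mathrm{sn}_{K_N}(t\ell)}{\mathrm{sn}_{K_N}(\ell)}\,j_2(1).$$
Also $j_1(t)\ge(1-t)j_1(0)+tj_1(1)$. Hölder's inequality gives
$$\mathcal J_t^{1/N}\ge\beta_{1-t}(\ell)\mathcal J_0^{1/N}+\beta_t(\ell)\mathcal J_1^{1/N}.$$
By (13), inequality (1) holds for the densities of each tube.

At time $t$ the tubes have disjoint images, because $e_t$ is injective. So the density of a tube equals the full density almost everywhere on its image. At times $0$ and $1$ it is at most the full density. This proves (1).

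It remains to deduce the curvature-dimension conditions. A lift $\eta$ of $\pi$ exists by measurable selection, and $\mu_t=(e_t)_\#\eta$ is a geodesic for the $q$-Lorentz–Wasserstein distance. Integrating (1) gives
$$\int f_t^{1-1/N}d\mathfrak m\ge\int\Big[\beta_{1-t}(\tau(x,y))f_0(x)^{-1/N}+\beta_t(\tau(x,y))f_1(y)^{-1/N}\Big]d\pi(x,y).$$
This inequality, for $N$ and all larger exponents, is the defining inequality of $\mathsf{TCD}_q(-(n-1)K,N)$.

For the entropic condition, put $\kappa=(n-1)K/N$ and $\sigma_t(\ell)=\mathrm{sn}_\kappa(t\ell)/\mathrm{sn}_\kappa(\ell)$. Then $\beta_t\ge\sigma_t$ [S, Lemma 1.2], and
$$(x,y,\ell^2)\mapsto\log\big(\sigma_{1-t}(\ell)e^x+\sigma_t(\ell)e^y\big)$$
is convex [EKS, Lemma 2.11]. Take logarithms in (1), integrate, and apply Jensen's inequality. For finite endpoint entropies and finite $\Theta=\|\tau\|_{L^2(\pi)}$, we get
$$e^{-\mathrm{Ent}(\mu_t)/N}\ge\sigma_{1-t}(\Theta)\,e^{-\mathrm{Ent}(\mu_0)/N}+\sigma_t(\Theta)\,e^{-\mathrm{Ent}(\mu_1)/N}.$$
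The same argument applies on every subinterval. This is $\mathsf{TCD}^e_q(-(n-1)K,N)$. ∎

**Proof of Theorem C.** Let $\nu$ be the measure, and let $x$ lie in a patch $W$. Fix a compact set $V_1\subset I^+(x)\cap W$ of positive measure. Given a small $t>0$, choose a compact neighbourhood $V_0\subset B(x,t)$ of $x$, all of whose points chronologically precede all points of $V_1$. Let $V_t$ be the set of $t$-intermediate points between $V_0$ and $V_1$. By Lemma 2(a), $V_t\subset B(x,Ct)$.

Either condition implies the timelike Brunn–Minkowski inequality ([CM1, Proposition 3.4], [B, Proposition 3.11]). Dropping its $V_0$ term, it gives $\nu(V_t)^{1/N}\ge ct\,\nu(V_1)^{1/N}$, with $c>0$ depending only on $k$, $N$ and $W$.

Hence $\liminf_{r\to0}r^{-N}\nu(B(x,r))>0$ at every $x\in W$. By [F, 2.10.19], $\mathcal H^N$ is $\sigma$-finite on $W$. So $\dim X\le N$. ∎
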